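\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[inner=3cm,outer=3cm,bottom=3.5cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\dpw}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
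\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Noetherian operators, simple singularities and finite representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth algebra $R$, every primary ideal is described by finitely many operators from the ring $D(R)$ of differential operators. We prove the same for all simple (ADE) complex hypersurface singularities of dimension at least two, and we show that an isolated hypersurface singularity is simple if and only if all its small deformations have this property. For quasi-homogeneous singularities no deformation is needed, except possibly for double points of corank at least four. In positive characteristic, we prove that an $F$-pure domain $R$ has a simple ring $D(R)$ if and only if $R$ is strongly $F$-regular and has finite $F$-representation type. This is a converse to a theorem of Smith and Van den Bergh, and it produces strongly $F$-regular rings for which $D(R)$ is not simple.
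\end{abstract}

\maketitle

\section{Introduction}

A primary ideal in a polynomial ring is determined by its radical and finitely many differential operators. These \textit{Noetherian operators} come from the work of Ehrenpreis \cite{Ehr} and Palamodov \cite{Pal} on linear partial differential equations. For an algebra $R$ essentially of finite type over a field $\kk$, Cid-Ruiz \cite{CR} showed that a $\pp$-primary ideal $I$ is always the common kernel of differential operators $R\to R/\pp$. When $R$ is smooth, he showed that the operators can be taken in the ring $D(R)=\Diff_{R/\kk}(R,R)$, in the sense that
\begin{equation}\label{eq_N}
I=\{f\in R\mid \delta_1(f),\ldots,\delta_q(f)\in\pp\}\quad\text{for some }\delta_1,\ldots,\delta_q\in D(R).
\end{equation}
We say that $R$ has \textit{intrinsic Noetherian operators} if every primary ideal admits such a description. It is observed in \cite{CR} that the cubic cone of Bernstein, Gelfand and Gelfand \cite{BGG} does not have this property.

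A local domain with intrinsic Noetherian operators is \textit{$D$-simple}, that is, simple as a $D(R)$-module. Levasseur and Stafford asked which rings are $D$-simple, and for which rings with rational singularities $D(R)$ is a simple ring \cite[Questions 0.13.3 and 0.13.1]{LS}. The closest earlier results are the following.
\begin{itemize}
\item Direct summands of polynomial rings are $D$-simple \cite{Smi}, and so are quadric cones \cite{LS,BJN}. The first class includes the two-dimensional simple singularities.
\item Hsiao \cite{Hsi} related $D$-simplicity to bigness of the tangent bundle. It follows from the work of Mallory \cite{Mal} and of H\"oring, Liu and Shao \cite{HLS} that cones over smooth hypersurfaces of degree at least three are not $D$-simple, even when their singularities are rational.
\item In positive characteristic, an $F$-pure domain is $D$-simple if and only if it is strongly $F$-regular \cite{Smi}. Smith and Van den Bergh \cite{SVdB} introduced \textit{finite $F$-representation type}, and proved that $D(R)$ is simple for strongly $F$-regular graded rings of this type.
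\end{itemize}

Our purpose is to show that both questions are tied to finite representation type.

\medskip

The first result concerns the simple singularities $A_k$, $D_k$, $E_6$, $E_7$, $E_8$. They are exactly the hypersurface singularities of finite Cohen--Macaulay type \cite{BGS,Kno}. By the \textit{small deformations} of an isolated singularity $\{f=0\}$ we mean the local rings of the fibers of a polynomial miniversal deformation, at the points of a sufficiently small Euclidean neighborhood of the origin. The singularity itself is one of them.

\begin{headthm}\label{thmA}
For an isolated complex hypersurface singularity of dimension at least two, the following conditions are equivalent:
\begin{enumerate}[(i)]
\item It is a simple singularity.
\item All its small deformations have intrinsic Noetherian operators.
\item All its small deformations are $D$-simple.
\end{enumerate}
\end{headthm}

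The Noetherian operators are built from Dunkl operators. The construction also gives a Zariski--Nagata theorem on simple singularities, up to a linear change of exponents (Corollary \ref{cor_ZN}).

Recall that the \textit{corank} of a hypersurface singularity is the corank of its Hessian. The second result dispenses with deformations for most graded singularities.

\begin{headthm}\label{thmB}
Let $(R,\mm)$ be the local ring of a quasi-homogeneous isolated complex hypersurface singularity of dimension at least two. Suppose that it has multiplicity at least three or corank at most three; one of these always holds if $\dim R\le3$. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item $R$ is a simple singularity.
\item $R$ has intrinsic Noetherian operators.
\item $R$ is $D$-simple.
\item Some operator in $D(R)$ sends an element of $\mm$ to a unit.
\end{enumerate}
\end{headthm}

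We do not prove Theorem \ref{thmB} for double points of corank at least four, nor for singularities that are not quasi-homogeneous. For these we only have Theorem \ref{thmA}.

\medskip

In positive characteristic, Smith's theorem shows that $D$-simplicity is much more common. There, finite representation type is detected by the simplicity of the ring $D(R)$, and the answer is complete for $F$-pure domains.

\begin{headthm}\label{thmC}
Let $R$ be an $F$-finite Noetherian domain of characteristic $p>0$.
\begin{enumerate}[(i)]
\item If $D(R)$ is a simple ring, then $R$ has finite $F$-representation type.
\item If $R$ is $F$-pure, then $D(R)$ is a simple ring if and only if $R$ is strongly $F$-regular and has finite $F$-representation type.
\end{enumerate}
\end{headthm}

The new implication is $(i)$, and its proof is short. To our knowledge, it was not known whether $D(R)$ is simple for every strongly $F$-regular ring. The answer is negative already for $\kk[u,v,z_1,z_2]/(uv-z_1^4-z_2^4)$, in every odd characteristic (Example \ref{ex_p}).

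\medskip

Section \ref{sec_diff} collects preliminaries. Section \ref{sec_simple} constructs the operators on simple singularities. Section \ref{sec_nonsimple} proves Theorems \ref{thmA} and \ref{thmB}, and Section \ref{sec_p} proves Theorem \ref{thmC}. Examples are given in Section \ref{sec_ex}.

\section{Differential operators}\label{sec_diff}

We write $D^n(R)$ for the operators of order at most $n$. The \textit{differential powers} of a prime ideal $\pp$ are the ideals
$$
\pp\dpw{n}=\{f\in R\mid \delta(f)\in\pp\text{ for all }\delta\in D^{n-1}(R)\},
$$
with $\pp\dpw{n}=R$ for $n\le 0$. They commute with localization and contain $\pp^{(n)}$ (see \cite{BJN,CR}). By definition, $\delta(\pp\dpw{n})\subseteq\pp\dpw{n-m}$ for $\delta\in D^m(R)$.

\begin{lemma}\label{lem_crit}
Let $(R,\mm)$ be the local ring of a complex variety at a closed point that is at worst an isolated singularity. Then the following statements hold:
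\begin{enumerate}[(i)]
\item $R$ has intrinsic Noetherian operators if and only if every power of $\mm$ contains some $\mm\dpw{n}$. In this case $R$ is $D$-simple.
\item The ideals $\mm\dpw{n}\widehat R$ depend only on the completion $\widehat R$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(i)$ If $I=\mm^N$ is described as in \eqref{eq_N} by operators of order less than $n$, then $\mm\dpw{n}\subseteq\mm^N$.

Conversely, let $I$ be $\mm$-primary and choose $n$ with $\mm\dpw{n}\subseteq I$. The functionals $f\mapsto\delta(f)\bmod\mm$, for $\delta\in D^{n-1}(R)$, form a vector space with common kernel $\mm\dpw{n}$. This kernel has finite codimension, so they form the whole dual of $R/\mm\dpw{n}$, and finitely many of them cut out $I$. If $I$ is $\pp$-primary with $\pp\ne\mm$, then $R_\pp$ is smooth, and $IR_\pp$ has a description \eqref{eq_N} by \cite[Corollary B]{CR}. Clearing denominators gives one for $I$.

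Finally, a proper $D(R)$-stable ideal is contained in every $\mm\dpw{n}$, so it is zero by Krull's intersection theorem.

$(ii)$ Differential operators are $\mm$-adically continuous, and the module of principal parts $P^n_{R/\CC}$ is finitely generated. Hence $D^n(\widehat R)=\Hom_R(P^n_{R/\CC},\widehat R)=\widehat R\otimes_R D^n(R)$. It follows that $\mm\dpw{n}\widehat R$ is the $n$-th differential power of $\mm\widehat R$.
\end{proof}

Thus we may replace a singularity by any analytic normal form.

\section{Noetherian operators on simple singularities}\label{sec_simple}

We use the following presentation of the simple singularities.

\begin{setup}\label{setup_W}
Let $W$ be a finite reflection group on $V=\CC^2$, all of whose reflections have order two. For each reflecting line $H$, let $s_H$ be its reflection and $\alpha_H$ a linear equation. Set $\Delta=\prod_H\alpha_H$ and $N=\deg\Delta$. Then $S=\CC[V]^W=\CC[z_1,z_2]$ is a polynomial ring containing $g=\Delta^2$. For $r\geq1$, set
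$$
R=S[x_1,\ldots,x_r]/(x_1^2+\cdots+x_r^2-g).
$$
We grade $R$ by the grading of $\CC[V]$ together with $\deg x_a=N$, and we let $\mm$ be its irrelevant ideal.
\end{setup}

The plane curve $\{g=0\}$ is classically known (see \cite{LT} for the groups and their invariants):
$$
\begin{array}{c|ccccc}
W& G(k+1,k+1,2)&G(2k-4,k-2,2)&G_{12}&G_{13}&G_{22}\\ \hline
g& A_k&D_k&E_6&E_7&E_8
\end{array}
$$
So every simple singularity of dimension $r+1\ge2$ occurs in Setup \ref{setup_W}.

We first produce operators on $S$ that depend on a parameter. For $c\in\CC$, conjugation by $g^c$ is the automorphism of $D(S_g)$ that fixes $S_g$ and sends $\partial_i$ to $\partial_i-c\,g_i/g$, where $g_i=\partial g/\partial z_i$. Part $(ii)$ below is a form of the well-known shift symmetry of Calogero--Moser operators (compare \cite{BEG}).

\begin{lemma}\label{lem_Dunkl}
For each homogeneous $b\in\Sym(V)^W$ of degree $m$ there is $L_b(k)\in D(S_g)[k]$, of total degree at most $m$ in $\partial_1,\partial_2,k$, such that:
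\begin{enumerate}[(i)]
\item $L_b(k)$ preserves $S$ for all $k\in\CC$.
\item $g^{k-1/2}L_b(k)\,g^{1/2-k}$ preserves $S$ for all $k\in\CC$.
\item If $k\geq0$ and $0\ne\varphi\in S$ is homogeneous of degree $m$, then $L_b(k)\varphi=1$ for a suitable $b$ of degree $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $y\in V$, consider the Dunkl operator
$$
T_y(k)=\partial_y+k\sum_H\frac{\alpha_H(y)}{\alpha_H}(1-s_H).
$$
These operators commute, preserve $\CC[V]$, and are $W$-equivariant in $y$ \cite{DO}. Write $b(T(k))=\sum_{\gamma\in W}P_\gamma(k)\gamma$, where the $P_\gamma(k)$ are differential operators on $V^\circ=\{\Delta\neq0\}$. The operator $L_b(k)=\sum_\gamma P_\gamma(k)$ agrees with $b(T(k))$ on invariant functions, and it is $W$-invariant. So it descends along the \'etale cover $V^\circ\to\Spec S_g$. The degree bound and part $(i)$ follow.

$(ii)$ The algebra $D(V^\circ)\rtimes W$ has an automorphism $\Gamma$ that fixes $W$ and conjugates $D(V^\circ)$ by $\Delta^{2k}$. It also has an automorphism $\iota$ that fixes $D(V^\circ)$ and sends $\gamma$ to $\det(\gamma)\gamma$. We have
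$$
\Gamma(T_y(k))=\partial_y-k\sum_H\frac{\alpha_H(y)}{\alpha_H}(1+s_H)=\iota(T_y(-k)).
$$
Therefore $\Delta^{2k}P_\gamma(k)\Delta^{-2k}=\det(\gamma)P_\gamma(-k)$. Since $\gamma\Delta=\det(\gamma)\Delta$, for $\psi\in S$ we obtain
$$
\big(\Delta^{2k}L_b(k)\Delta^{-2k}\big)(\Delta\psi)=b(T(-k))(\Delta\psi).
$$
The right side is an anti-invariant polynomial, so it lies in $\Delta S$. Dividing by $\Delta$ gives the claim.

$(iii)$ Let $y_i$ and $y_i^*$ be dual bases of $V$ and $V^*$. On forms of degree $m>0$, the operator $\sum_i y_i^*T_{y_i}(k)$ equals $m+k\sum_H(1-s_H)$. This is positive definite for a $W$-invariant Hermitian product. So no nonzero form of positive degree is killed by all the $T_y(k)$. By induction, some monomial of degree $m$ in these operators sends $\varphi$ to a nonzero constant. Average this monomial over $W$ and rescale.
\end{proof}

Let $\mathcal H_\ell\subset\CC[x_1,\ldots,x_r]$ be the space of harmonic forms of degree $\ell$. The nonzero $\mathcal H_\ell$ are pairwise non-isomorphic irreducible representations of $O(r)$, and
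$$
R=\bigoplus_{\ell\geq0}\mathcal H_\ell\otimes S.
$$
The idea is to let $L_b(k)$ act on each summand with $k$ depending on $\ell$. The number $\ell$ is not the eigenvalue of a differential operator in general, but a quadratic function of it is. The two symmetric properties in Lemma \ref{lem_Dunkl} make this sufficient.

\begin{proposition}\label{prop_lower}
Let $\ell_0\ge0$, and let $0\neq\varphi\in S$ be homogeneous of degree $m$. Then there exists $\delta\in D^m(R)$ such that $\delta(h\varphi)=h$ for all $h\in\mathcal H_{\ell_0}$.
\end{proposition}
\begin{proof}
Set $s_\ell=\ell+r/2-1$, so that $s_\ell+1/2\geq0$. Choose $b$ with $L_b(s_{\ell_0}+1/2)\varphi=1$, and define
$$
M(s)=g^{s/2}L_b(s+1/2)\,g^{-s/2}\in D(S_g)[s].
$$
By parts $(i)$ and $(ii)$ of Lemma \ref{lem_Dunkl}, both $g^{-s/2}M(s)g^{s/2}$ and $g^{-s/2}M(-s)g^{s/2}$ preserve $S$. The operator
$$
M_0(s)=\frac{M(s)+M(-s)}{2}+s_{\ell_0}\,\frac{M(s)-M(-s)}{2s}
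$$
is a polynomial in $s^2$, and $M_0(s_{\ell_0})=M(s_{\ell_0})$. Moreover, $g^{-s/2}M_0(s)g^{s/2}$ preserves $S$ for $s\neq0$, and hence for all $s$, since it depends polynomially on $s$. Write
$$
M_0(s)=\sum_{|\beta|+2i\le m}c_{\beta,i}\,\partial^\beta s^{2i},\qquad c_{\beta,i}\in S_g .
$$

Now consider the following operators on $R_g$:
$$
\nabla_i=\partial_{z_i}+\frac{g_i}{2g}\Big(\sum_a x_a\partial_{x_a}+\frac r2-1\Big),\qquad
\Omega=\Big(\frac r2-1\Big)^2-\sum_{a<a'}(x_a\partial_{x_{a'}}-x_{a'}\partial_{x_a})^2 .
$$
They are well defined, because the vector fields involved preserve the ideal generated by $\sum x_a^2-g$. For $h\in\mathcal H_\ell$ and $\psi\in S_g$ we have
$$
\Omega(h\psi)=s_\ell^2\,h\psi,\qquad \nabla_i(h\psi)=h\cdot\big(g^{-s_\ell/2}\partial_i\,g^{s_\ell/2}\big)(\psi).
$$
Hence $\delta=\sum c_{\beta,i}\nabla^\beta\Omega^i\in D^m(R_g)$ satisfies
$$
\delta(h\psi)=h\cdot\big(g^{-s_\ell/2}M_0(s_\ell)\,g^{s_\ell/2}\big)(\psi).
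$$
It preserves every $\mathcal H_\ell\otimes S$, so $\delta\in D^m(R)$. For $\ell=\ell_0$ and $\psi=\varphi$, the right side is $h$.
\end{proof}

\begin{theorem}\label{thm_ADE}
In Setup \ref{setup_W}, we have $\mm\dpw{n}\subseteq R_{\geq n/2}$ for all $n$. In particular, simple singularities of dimension at least two have intrinsic Noetherian operators.
\end{theorem}
\begin{proof}
The differential powers of $\mm$ are homogeneous and $O(r)$-stable. So each of them is spanned by subspaces $\mathcal H_\ell\,\varphi\neq0$ with $\varphi\in S$ homogeneous. Suppose that $\mathcal H_\ell\,\varphi\subseteq\mm\dpw{n}$. Proposition \ref{prop_lower} gives $\mathcal H_\ell\subseteq\mm\dpw{n'}$, where $n'=n-\deg\varphi$.

If $\ell>0$, choose $h\in\mathcal H_\ell$ and $a$ with $\partial_{x_a}h\neq0$. The component of $x_ah$ in $\mathcal H_{\ell-1}\otimes S$ is $g\,\partial_{x_a}h/(2\ell+r-2)$. By $O(r)$-stability, $\mathcal H_{\ell-1}\,g\subseteq\mm\dpw{n'}$. Proposition \ref{prop_lower} then gives $\mathcal H_{\ell-1}\subseteq\mm\dpw{n'-2N}$.

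After $\ell$ such steps we get $1\in\mm\dpw{n'-2N\ell}$, which forces $n\le\deg\varphi+2N\ell$. The elements of $\mathcal H_\ell\,\varphi$ have degree $\deg\varphi+N\ell\geq n/2$. The last assertion follows from Lemma \ref{lem_crit}.
\end{proof}

\begin{corollary}\label{cor_ZN}
In Setup \ref{setup_W}, there is a constant $C$, depending only on $W$, such that $\pp\dpw{Cn}\subseteq\pp^{(n)}\subseteq\pp\dpw{n}$ for all primes $\pp\subset R$ and all $n\geq1$.
\end{corollary}
\begin{proof}
If $\pp\ne\mm$, then $R_\pp$ is smooth and $\pp\dpw{n}=\pp^{(n)}$ by \cite[Theorem C]{CR}. For $\pp=\mm$, take $C=2\max\{N,\deg z_1,\deg z_2\}$ and apply Theorem \ref{thm_ADE}.
\end{proof}

\section{Singularities that are not simple}\label{sec_nonsimple}

We now show that many graded rings have no operators of negative degree. As in \cite{BGG,Hsi,Mal}, we work with principal symbols.

\begin{setup}\label{setup_qh}
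Let $f\in\CC[x_1,\ldots,x_\nu]$, with $\nu\geq3$, have an isolated critical point at the origin. Assume that $f$ has degree $1$ for positive rational weights $w_i=\deg x_i$. Set $R=\CC[x]/(f)$, $X=\Spec R$ and $X^\circ=X\setminus\{0\}$. The algebra of \textit{symbols} is
$$
\Sy(X)=\OO(T^*X^\circ)=\bigoplus_{j\geq0}H^0(X^\circ,\Sym^jT_X).
$$
\end{setup}

Since $R$ is normal, a symbol of order $j$ is a form $\sigma(x,\xi)\in R[\xi_1,\ldots,\xi_\nu]$ of degree $j$ in $\xi$ that is invariant under $\xi\mapsto\xi+t\,df$. The domain $\Sy(X)$ has a second grading, the \textit{degree}, with $\deg\xi_i=-w_i$. A \textit{negative symbol} is a nonzero symbol that is homogeneous for both gradings and has negative degree.

Two remarks will be used repeatedly. First, the principal symbol of a nonzero homogeneous operator has the same degree as the operator. So, if there are no negative symbols, then the irrelevant ideal of $R$ is $D(R)$-stable. Second, the Euler field $\theta=\sum w_ix_i\xi_i$ has degree $0$ and no zeros on $X^\circ$. So $\{\theta=0\}$ is a smooth irreducible hypersurface of $T^*X^\circ$. After dividing by a power of $\theta$, we may assume that a negative symbol does not vanish identically on it.

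We also note that, if $f\in(x)^3$, then
\begin{equation}\label{eq_weights}
2\max_i w_i+\min_i w_i\le1 .
\end{equation}
Indeed, if $w_1$ is the largest weight, then $df$ does not vanish on the $x_1$-axis. So $f$ contains a monomial $x_1^kx_i$, and $k\geq2$.

The first lemma allows us to remove squares from the equation.

\begin{lemma}\label{lem_square}
Let $h$ be quasi-homogeneous of degree $1$ in at least two variables, with an isolated critical point. Give $u,v,t$ the weight $1/2$. If $X=\{uv=h\}$ has a negative symbol, then so does $Y=\{t^2=h\}$.
\end{lemma}
\begin{proof}
Let $\CC^*$ act on $X$ by $(u,v)\mapsto(\lambda u,\lambda^{-1}v)$, and let $\tau$ exchange $u$ and $v$. Take a nonzero weight component of a negative symbol and multiply it by its image under $\tau$. This gives a $\CC^*$-invariant negative symbol $\sigma$.

The vector field $u\partial_u-v\partial_v$ vanishes only in codimension two. So its symbol, which is invariant and has degree $0$, defines a reduced irreducible divisor $Z\subset T^*X^\circ$. After dividing by this symbol, we may assume that $\sigma|_Z\neq0$.

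The fixed locus of $\tau$ on $T^*X^\circ$ is $T^*Y^\circ$. It is contained in $Z$, since $\tau$ changes the sign of the equation of $Z$. It has codimension one in $Z$ and is not $\CC^*$-stable, so its $\CC^*$-orbit is dense in $Z$. Therefore $\sigma|_{T^*Y^\circ}$ is nonzero, and it is a negative symbol on $Y$.
\end{proof}

Part $(i)$ of the next proposition is the phenomenon found in \cite{BGG}. For equal weights, part $(ii)$ is covered by \cite{HLS}.

\begin{proposition}\label{prop_mult3}
In Setup \ref{setup_qh}, there are no negative symbols in the following cases:
\begin{enumerate}[(i)]
\item $\nu=3$ and $w_1+w_2+w_3\le1$.
\item $f\in(x)^3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sigma$ be a symbol of order $j$ and degree $e$ that is nonzero modulo $\theta$. We must show that $e\geq0$. Write $f_i=\partial f/\partial x_i$.

$(i)$ On $X^\circ$, the line bundle $T_X/\theta\cong\bigwedge^2T_X$ is generated by the bivector $f_1\partial_2\wedge\partial_3+f_2\partial_3\wedge\partial_1+f_3\partial_1\wedge\partial_2$, which has degree $1-\sum w_i\geq0$. Modulo $\theta$, the symbol $\sigma$ is the $j$-th power of this generator times a nonzero element of $R$. So $e\geq0$.

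$(ii)$ Order the weights so that $w_1\geq\cdots\geq w_\nu$. For $c\in\CC^{\nu-1}$, set
$$
A=w_\nu x_\nu,\qquad B=\sum_{i<\nu}w_ic_ix_i,\qquad \eta=(c_1A,\ldots,c_{\nu-1}A,-B).
$$
At a point with $x_\nu\neq0$, the covectors $\eta$ fill the hyperplane $\{\theta=0\}$ as $c$ varies. So $G=\sigma(x,\eta)\in R$ is nonzero for general $c$. The coefficient of $\xi^\beta$ in $\sigma$ has degree $e+\sum w_i\beta_i$. Hence all homogeneous components of $G$ have degree at most $e+j(w_1+w_\nu)$.

Consider the ideal $J=(c_1f_i-c_if_1\mid 2\le i\le\nu-1)\subset R$. The locus $\{f_1=\cdots=f_{\nu-1}=0\}$ is a curve, because $f_1,\ldots,f_\nu$ vanish together only at the origin. Away from this locus, $V(J)$ is a general fiber of the map $(f_1:\cdots:f_{\nu-1})$ from $X$ to $\mathbb P^{\nu-2}$. Thus $\dim V(J)\le1$. Since $R$ is Cohen--Macaulay of dimension $\nu-1$, the ideal $J$ is generated by a regular sequence, and the origin is not an associated point of $J^j$.

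Modulo $J$ we have $df=(\lambda c_1,\ldots,\lambda c_{\nu-1},f_\nu)$, where $\lambda=f_1/c_1$. Euler's relation gives $\lambda B+f_\nu A\equiv0$. At each point of $V(J)\cap X^\circ$, one of $\lambda$ and $f_\nu$ is a unit. So near such a point $(A,-B)\equiv a\,(\lambda,f_\nu)$ for some regular function $a$, that is, $\eta\equiv a\,df$ modulo $J$. There we get
$$
G=\sigma(x,\eta-a\,df)\in J^j .
$$
Hence $G\in J^j$ on $X^\circ$, and so in $R$. Each $f_i$ has degree at least $1-w_1$, so all components of $G$ have degree at least $j(1-w_1)$. Comparing the two bounds and using \eqref{eq_weights}, we obtain $e\geq j(1-2w_1-w_\nu)\geq0$.
\end{proof}

It remains to treat double points of corank three. Let $g\in(z_1,z_2,z_3)^3$ have an isolated critical point and degree $1$ for weights $w_1\geq w_2\geq w_3$. Then $g$ is irreducible, and the quotient stack
$$
\Cu=[(V(g)\setminus\{0\})/\CC^*]
$$
is a smooth proper connected orbifold curve. We write $\OO(e)$ for the line bundle whose sections are the functions of degree $e$, and we normalize degrees so that $\deg\OO(e)=e$. By the weighted B\'ezout formula, every point of $\Cu$ has degree at least $w_2w_3$. The point $(1,0,0)$, if it lies on $\Cu$, has degree exactly $w_2w_3$.

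Consider the rank two bundle
$$
\EE=\big(\OO(w_1)\oplus\OO(w_2)\oplus\OO(w_3)\big)/\OO\,\theta .
$$
By \eqref{eq_weights}, $\deg\EE=w_1+w_2+w_3\le1$. The kernel of the surjection $dg\colon\EE\to\OO(1)$ is $T_\Cu$, so $\deg T_\Cu\le0$.

\begin{lemma}\label{lem_slope}
Every subbundle of $\EE$ has slope at most $1/2$.
\end{lemma}
\begin{proof}
It suffices to show that every line bundle quotient $\QQ$ of $\EE$ satisfies
\begin{equation}\label{eq_Q}
\deg\QQ\geq w_1+w_2+w_3-\tfrac12 .
\end{equation}
The quotient is given by sections $a_i$ of $\QQ(-w_i)$ with no common zero and with $\sum w_iz_ia_i=0$.

Suppose that $a_1=0$. Then $\QQ=\OO(w_2+w_3)(-P)$, where $P$ is the divisor of common zeros of $z_2$ and $z_3$. This divisor is either zero or the reduced point $(1,0,0)$. So $\deg\QQ\geq w_2+w_3-w_2w_3$. By \eqref{eq_weights}, $w_1+w_2w_3\le w_1+w_3/2\le1/2$, and \eqref{eq_Q} follows.

Suppose that $a_1\neq0$. We must show that its divisor has degree at least $w_2+w_3-1/2$. This divisor is nonzero. Otherwise $\QQ=\OO(w_1)$, and we would get a relation $z_1\in(z_2,z_3)$ in $\CC[z]/(g)$. So the divisor has degree at least $w_2w_3$, which suffices when $(1-w_2)(1-w_3)\geq1/2$.

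Since $g$ is not divisible by $z_3$, we have $w_2\le1/3$. So we are done if $w_3\le1/4$. If $w_3>1/4$, then $g$ is a smooth cubic form. Its partial derivatives satisfy no relation with linear coefficients, so all the weights are $1/3$. In this case $\QQ(-w_1)$ is a nontrivial globally generated line bundle on an elliptic curve. Thus $a_1$ has at least two zeros, of total degree at least $2/9>1/6$.
\end{proof}

\begin{proposition}\label{prop_corank3}
With $g$ as above, $X=\{t^2=g\}$ has no negative symbols.
\end{proposition}
\begin{proof}
Suppose that $\sigma$ is a negative symbol that is nonzero modulo $\theta$. After multiplying it by its conjugate, we may assume that it is invariant under $t\mapsto-t$. Let $j$ be its order and $e<0$ its degree. Through the double cover $X\to\mathbb A^3$, it defines a nonzero section of $\Sym^j(T_{\mathbb A^3}/\theta)$ on $\mathbb A^3\setminus\{0\}$. Write this section as $g^y\sigma'$, where $\sigma'$ does not vanish identically on $V(g)$. Then $\sigma'$ restricts to a nonzero section of $\Sym^j\EE\otimes\OO(e-y)$ on $\Cu$.

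Near a general point of $V(g)$, choose a frame $\theta,\partial',\partial_g$ of $T_{\mathbb A^3}$ with $\partial'(g)=0$ and $\partial_g(g)=1$. The image of $T_X$ is generated by $\theta$, $\partial'$ and $t\,\partial_g$. So the coefficient of $\partial_g^k\,\partial'^{\,j-k}$ in $g^y\sigma'$ is divisible by $t^k$. Being invariant, it is divisible by $g^{\lceil k/2\rceil}$. Hence only terms with $k\le2y$ survive in $\sigma'|_\Cu$. With $k_0=\min\{j,2y\}$, this says that $\sigma'|_\Cu$ is a section of the subbundle
$$
T_\Cu^{\otimes(j-k_0)}\otimes\Sym^{k_0}\EE\otimes\OO(e-y).
$$
In characteristic zero, the maximal slope of $\Sym^{k_0}\EE$ is $k_0$ times that of $\EE$. For an orbifold curve, this is seen on a finite Galois cover by a smooth projective curve. By Lemma \ref{lem_slope}, the displayed bundle has maximal slope at most $k_0/2+e-y\le e<0$. So it has no nonzero sections, a contradiction.
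\end{proof}

We can now prove the first two main results.

\begin{proof}[Proof of Theorem \ref{thmB}]
Theorem \ref{thm_ADE} gives $(i)\Rightarrow(ii)$, and Lemma \ref{lem_crit} gives $(ii)\Rightarrow(iii)$. The implication $(iii)\Rightarrow(iv)$ is clear.

Suppose that $R$ is not a simple singularity. By \cite{Sai71} and Lemma \ref{lem_crit}$(ii)$, we may take its equation to be $x_1^2+\cdots+x_r^2-g(z_1,\ldots,z_c)$, where $g\in(z)^3$ is quasi-homogeneous and $c$ is the corank. To contradict $(iv)$, it suffices to show that there are no negative symbols.

If $r=0$, this is Proposition \ref{prop_mult3}$(ii)$. If $r\geq1$, then $c\le3$ by hypothesis, and $c\geq2$ since $R$ is not of type $A$. By Lemma \ref{lem_square} we may assume that $r=1$. For $c=3$ we apply Proposition \ref{prop_corank3}. For $c=2$, we have a quasi-homogeneous surface singularity that is not simple. The sum of its three weights is then at most $1$ \cite{Sai74}, and Proposition \ref{prop_mult3}$(i)$ applies.
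\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We use two facts from Arnold's classification \cite[\S15]{AGV}. A simple singularity deforms only to simple singularities and smooth points. Every other isolated hypersurface singularity has arbitrarily small deformations of type $P_8$, $X_9$ or $J_{10}$. These three types are quasi-homogeneous, are not simple, and have corank at most three.

The first fact, Theorem \ref{thm_ADE} and \cite[Corollary B]{CR} give $(i)\Rightarrow(ii)$. Lemma \ref{lem_crit} gives $(ii)\Rightarrow(iii)$. The second fact and Theorem \ref{thmB} give $(iii)\Rightarrow(i)$.
\end{proof}

\section{Simplicity in positive characteristic}\label{sec_p}

\begin{setup}\label{setup_p}
Let $R$ be a Noetherian domain of characteristic $p>0$ that is module-finite over $R^p$, and set $D(R)=\Diff_{R/\mathbb F_p}(R,R)$.
\end{setup}

If $R$ is essentially of finite type over a perfect field $\kk$, this ring is $\Diff_{R/\kk}(R,R)$. In general one has (see \cite{Smi,SVdB})
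\begin{equation}\label{eq_level}
D(R)=\bigcup_{e\geq0}\End_{R^{p^e}}(R).
\end{equation}
We write $F^e_*R$ for $R$ viewed as a module through the $e$-th power of Frobenius. For $a\le e$, the $R^{p^e}$-module $R^{p^a}$ is identified with $F^{e-a}_*R$. For a module $M$, let $\add M$ be the class of direct summands of finite direct sums of copies of $M$.

\begin{definition}
$R$ has \textit{finite $F$-representation type} if there is a finitely generated module $M$ such that $F^e_*R\in\add M$ for all $e\geq0$.
\end{definition}

For complete local rings and for graded rings over a field, the Krull--Schmidt theorem shows that this is the notion of \cite{SVdB}. Recall that $R$ is \textit{$F$-pure} if the inclusion $R^p\subseteq R$ splits over $R^p$. It is \textit{strongly $F$-regular} if for each $c\neq0$ there are $e\geq1$ and an $R^{p^e}$-linear map $R\to R^{p^e}$ sending $c$ to $1$.

\begin{proof}[Proof of Theorem \ref{thmC}]
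$(i)$ Since $R$ is a finitely generated $R^p$-module of positive rank, there is a nonzero $R^p$-linear map $\pi\colon R\to R^p$. We view it as an element of $D(R)$. By simplicity, we can write
$$
1=\sum_{i=1}^n a_i\,\pi\, b_i,\qquad a_i,b_i\in D(R).
$$
By \eqref{eq_level}, there is $e_0\geq1$ such that all the $a_i$ and $b_i$ are $R^{p^{e_0}}$-linear. For every $e\geq e_0$, the equation above factors the identity of $R$ as a composition of $R^{p^e}$-linear maps
$$
R\xrightarrow{\ (\pi b_i)\ }(R^p)^{\oplus n}\xrightarrow{\ (a_i)\ }R .
$$
Thus $F^e_*R\in\add F^{e-1}_*R$ for all $e\geq e_0$. By induction, every $F^e_*R$ belongs to $\add M$, where $M=\bigoplus_{e<e_0}F^e_*R$.

$(ii)$ Suppose that $R$ is $F$-pure and $D(R)$ is simple. In view of $(i)$, only strong $F$-regularity remains, and this is due to Smith \cite{Smi}. Indeed, for $c\neq0$ write $1=\sum a_i\,c\,b_i$ with $R^{p^e}$-linear operators $a_i,b_i$, and let $\rho\colon R\to R^{p^e}$ be a splitting. The map $x\mapsto\sum\rho\big(a_i(b_i(1)x)\big)$ is $R^{p^e}$-linear and sends $c$ to $1$.

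The converse is the theorem of Smith and Van den Bergh; we give a direct proof that needs no grading. Let $R$ be strongly $F$-regular, with $F^e_*R\in\add M$ for all $e$. Let $I_e\subseteq\End_R(M)$ be the submodule of maps that factor through a finite sum of copies of $F^e_*R$. Since $F^e_*R$ is a summand of $F^{e+1}_*R$, these submodules increase, so they stabilize at some $e_0$. For $e\geq e_0$, the module $F^e_*R$ is the image of an idempotent endomorphism of some $M^{\oplus n}$, and the entries of this idempotent lie in $I_e=I_{e_0}$. Therefore
\begin{equation}\label{eq_stable}
F^e_*R\in\add F^{e_0}_*R\qquad\text{for all }e\geq e_0 .
\end{equation}

Let $\mathcal J$ be a nonzero two-sided ideal of $D(R)$. A nonzero element of $\mathcal J$ of least order commutes with $R$, so it is an element $c\in R$. Choose an $R^{p^{e_1}}$-linear map $\rho\colon R\to R^{p^{e_1}}$ with $\rho(c)=1$. Then $\pi=\rho\, c\in\mathcal J$ is a projection of $R$ onto $R^{p^{e_1}}$. Apply \eqref{eq_stable} with $e=e_0+e_1$. It gives $R^{p^e}$-linear maps $b_i\colon R\to R^{p^{e_1}}$ and $a_i\colon R^{p^{e_1}}\to R$ with $\sum a_ib_i=1$. Both $a_i\pi$ and $b_i$ belong to $D(R)$ by \eqref{eq_level}. Hence $1=\sum(a_i\pi)\,\pi\,b_i\in\mathcal J$.
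\end{proof}

\section{Some examples}\label{sec_ex}

We start with the smallest case of the construction in Section \ref{sec_simple}.

\begin{example}
Let $W=G(2,2,2)$, so that $R=\CC[x,z]/(x_1^2+\cdots+x_r^2-z_1z_2)$ is a quadric cone. For a suitable $b$ of degree two, $L_b(k)=z_1\partial_{z_1}^2+(k+\frac12)\partial_{z_1}$. The operator
$$
z_1\partial_{z_1}^2+\Big(\sum_a x_a\partial_{x_a}+\frac r2\Big)\partial_{z_1}+\frac{z_2}{4}\sum_a\partial_{x_a}^2\ \in D^2(R)
$$
acts on $\mathcal H_\ell\otimes S$ as $L_b(\ell+\frac{r-1}{2})$. This is one of the classical second order operators on the quadric.
\end{example}

The next example shows how sharp the boundary is.

\begin{example}
Let $r\geq1$ and $2\le a\le b$, and let $R$ be the local ring of $x_1^2+\cdots+x_r^2+z_1^a+z_2^b=0$ at the origin. By Theorem \ref{thmB}, $R$ has intrinsic Noetherian operators if and only if $1/a+1/b>1/2$. Otherwise $\mm\dpw{n}=\mm$ for all $n\geq1$, and no $\mm$-primary ideal other than $\mm$ has a description \eqref{eq_N}. For $r\geq2$, all these singularities are rational.
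\end{example}

Strongly $F$-regular rings without finite $F$-representation type are known from \cite{SS} and \cite{Yao}, and Theorem \ref{thmC} applies to them. We finish with a three-dimensional one.

\begin{example}\label{ex_p}
Let $\kk$ be algebraically closed of odd characteristic $p$. Set $S=\kk[z_1,z_2]$, $g=z_1^4+z_2^4$ and $R=S[u,v]/(uv-g)$. Then $R$ is strongly $F$-regular, and hence $D$-simple, but $D(R)$ is not a simple ring.
\end{example}
\begin{proof}
Write $q=p^e$. The origin is the only singular point, and $R_g$ is regular. The coefficient of $(uv)^{q-1}$ in $g\,(uv-g)^{q-1}$ is $g$, which is not in $(z_1^q,z_2^q)$ for $q>4$. So $R$ is strongly $F$-regular by Glassbrenner's criterion \cite{Gla}. By Theorem \ref{thmC}, it remains to show that $R$ does not have finite $F$-representation type.

Let $B=R/(u-v)=S[t]/(t^2-g)$, where $t$ is the class of $u$. Give $u$, $v$ and $S$ the weights $1$, $-1$ and $0$, and set $a=(q-1)/2$. The sum $M$ of the components of $R$ of weight congruent to $a$ modulo $q$ is a direct summand of $R$ over $R^q$. Composing $R\to B$ with division by $t^a$ gives an $R^q$-linear and $S$-linear map $M\to B$, which sends $u^a$ to $1$ and $v^{q-a}$ to $t$.

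The relations $v^q u^a=g^av^{q-a}$ and $u^qv^{q-a}=g^{q-a}u^a$ show that $M/(u^q-v^q)M$ is generated over $S$ by $u^a$ and $v^{q-a}$. It surjects onto the free module $B=S\oplus St$, so it is isomorphic to $B$. Hence $F^e_*B$ is a direct summand of $B\otimes_RF^e_*R$. If $R$ had finite $F$-representation type, so would $B$.

However, $B$ is the section ring of a line bundle $L$ of degree two on an elliptic curve, and such rings are known not to have this type \cite{SVdB}. We recall the argument. The bundle $F^e_*L$ has rank $q$ and degree $2$. It is semistable, because its pullback under $F^e$ is an iterated extension of copies of $L$. Since $q$ is odd, it is indecomposable. So $F^e_*B$ has a graded indecomposable summand of rank $q$ for every $e$. Such a summand stays indecomposable after completion, and the unbounded ranks contradict finite $F$-representation type by the Krull--Schmidt theorem.
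\end{proof}

\end{document}
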